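# Polynomial vector fields on ℂ² with a transcendental invariant curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a polynomial vector field on ℂ² leaves invariant one closed non-algebraic analytic curve, then its foliation is a rational pull-back of a Riccati equation or has an algebraic integrating factor. Nothing is assumed about the topology of the curve, the singularities or the holonomy. Consequently, a planar polynomial vector field with a nonconstant entire first integral has a Liouvillian first integral.

## 1. Introduction

A *transcendental curve* is an irreducible closed analytic curve in ℂ² that is not algebraic. Which polynomial vector fields leave such a curve invariant? The previous answers known to me need additional hypotheses.

* **On the curve.** Malmquist [Ma] showed that if the curve is the graph of a meromorphic function, then the equation is a Riccati equation. Brunella [Br] treated curves with a transcendental *planar isolated end*. He showed that the foliation is then of Riccati type with respect to a polynomial with generic fibre ℂ or ℂ*. Bustinduy [Bu] studied trajectories isomorphic to ℂ*.
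* **On the solutions.** Bustinduy–Giraldo [BG], Guillot [Gu] and Rebelo–Reis [RR] assume that some solutions are entire, single-valued or meromorphic in time.
* **On the dynamics.** Camacho, Lins Neto and Sad [CLS] classify foliations with an algebraic limit set, assuming hyperbolic holonomy and restricting the singularities. Mafra [Mf] treats orbits of finite total curvature, also with restricted singularities. Claudon, Loray, Pereira and Touzet [CLPT] study smooth compact leaves with abelian or solvable holonomy.

We answer the question with no additional hypothesis.

**Theorem A.** *Let ℱ be the foliation of ℂ² defined by a polynomial 1-form ω, and suppose that ℱ has a transcendental invariant curve. Then ℱ is transversely projective, and at least one of the following holds.*

**(a)** *There are algebraically independent P, Q ∈ ℂ(x,y) and rational functions a, b, c of one variable such that ℱ is defined by*
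$$dQ-\big(a(P)Q^2+b(P)Q+c(P)\big)\,dP.$$

**(b)** *There are a nonzero f ∈ ℂ(x,y) and d ≥ 1 such that $f^{1/d}\omega$ is closed.*

Neither alternative can be omitted (§7). The theorem covers curves of infinite genus with no planar end, such as $y^2=e^x+1$, which is invariant under $2y\partial_x+(y^2-1)\partial_y$.

**Corollary B.** *A polynomial vector field on ℂ² with a nonconstant meromorphic first integral has a rational first integral or satisfies (a) or (b). If it has a nonconstant entire first integral, then it has a Liouvillian first integral.*

The proof requires the following extension of a theorem of Ueda.

**Theorem C.** *Let Y be a connected compact curve with simple normal crossings in a smooth surface. Suppose that Y has local equations $t_\alpha$ with $t_\alpha/t_\beta\equiv1 \bmod t_\alpha^n$, where n ≥ 1. Suppose also that the cocycle $(t_\alpha^{-n}-t_\beta^{-n})|_Y$ is nonzero in $H^1(Y,\mathcal O_Y)$. Then a punctured neighbourhood of Y carries a smooth strictly plurisubharmonic function tending to +∞ along Y.*

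Ueda [U] proved this for smooth Y. Koike [K] proved it when the dual graph is a tree and the class is nonzero on every component. We remove both restrictions.

**Method.** The starting point is the idea used in [Bu], following [Br], that one proper transcendental leaf constrains the whole foliation. We pass to a cyclic cover, use the properness of a single leaf to restrict the monodromy, and then integrate. Here no fibration is available in advance, so we carry this out along a divisor at infinity and then globalize. We use none of the statements of [Bu] (see Example 3).

## 2. Quoted results

A germ $s\mapsto s+cs^{k+1}+\cdots$ with c ≠ 0 is said to have *order k*. Asymptotic statements in a sector are meant in every closed subsector, near the vertex.

**(Q1) Fatou coordinates** [IY, §21]. Let h have order k, put $w=s^{-k}$, and suppose that $w\circ h=w+a+o(1)$ with a real. On each sector
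$$\Sigma_j=\{|\arg s-\pi j/k|<\pi/k\},\qquad j\in\mathbb Z/2k,$$
there is a holomorphic function $\tau_j=w(1+o(1))$ with $\tau_j\circ h=\tau_j+a$. On the overlap between consecutive central rays, $\tau_{j+1}=\tau_j+f_j(\tau_j)$. Here $f_j$ is holomorphic and a-periodic on an upper or lower half-plane, and has a finite limit as $|\operatorname{Im}\tau|\to\infty$.

**(Q2) Resonant saddles** [MM]. A singularity with eigenvalue ratio −m/m′, where m and m′ are positive integers, is generated in suitable coordinates by $m'u\partial_u-mv(1+O(uv))\partial_v$. If the ratio is −1, then either the singularity is analytically linearizable, or it is generated by
$$u\partial_u-v\big(1+(uv)^kA(u,v)\big)\partial_v,\qquad A(0,0)\ne0.$$
In the second case both separatrices have holonomy of order k.

**(Q3) Saddle-nodes** [MR]. In suitable coordinates a saddle-node is generated by $t^{k+1}\partial_t+(kbz+O(t))\partial_z$, with b ≠ 0, and the following hold with $w=t^{-k}$.

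* The strong separatrix t = 0 has Camacho–Sad index 0 and holonomy of order k.
* On each of the 2k sectors of opening less than 2π/k bisected by the rays Re(bw) = 0, there is a first integral $K_i=z_i\,t^\mu e^{bw}$. Here $z_i$ is holomorphic on the product of the sector with a disc, and $z_i\to z$ uniformly as t → 0.
* On the overlaps where Re(bw) → +∞, $K_{i+1}$ is an affine function of $K_i$.

**(Q4) Moments** [HL, HS]. Let $\Gamma^i$ be finitely many disjoint, smooth, closed complex curves in the complement of a ball in $\mathbb C^q$, and let $\epsilon_i=\pm1$. Then $\sum\epsilon_i\Gamma^i$ agrees near infinity with a holomorphic 1-chain of $\mathbb C^q$ if and only if
$$\sum\epsilon_i\int_{\Gamma^i\cap\{\|x\|=r\}}\psi=0$$
for all holomorphic 1-forms ψ on $\mathbb C^q$. Here r is any large regular value. Necessity is Stokes' theorem. For sufficiency, [HL] fills in the boundary. The resulting closed, locally rectifiable current is a holomorphic chain by [HS].

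**(Q5) Flat connections** [LPT, Theorem E]. A flat meromorphic $\mathfrak{sl}_2$-connection on a projective manifold satisfies at least one of the following, up to projective birational equivalence.

1. After a generically finite pull-back, its Riccati equation is $dz/z+\omega_*=0$ or $dz+\omega_*=0$, with $\omega_*$ a closed rational form.
2. It is a rational pull-back of a connection on a curve.
3. It has regular singularities and Zariski dense monodromy.

## 3. A divisor at infinity

From now on C is a transcendental invariant curve of ℱ. In particular, ℱ has no rational first integral.

Blow up ℙ² over the line at infinity until all singularities at infinity are reduced (Seidenberg). This gives a surface X. The curve D = X∖ℂ² is a tree of smooth rational curves whose classes are linearly independent.

Call an invariant component A of D *essential* if C accumulates at A on a transversal through a general point of A. By holonomy, this does not depend on the transversal. Let E be the union of the essential components.

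Near all but finitely many points of D∖E, the closure of C is a finite union of plaques. By the Remmert–Stein theorem, the closure of C in X∖E is analytic; we still call it C. By Chow's theorem, E ≠ ∅.

**Lemma 1.** *Let p be a singular point on an essential component A. Unless p is a saddle-node with strong separatrix A, the other separatrix at p lies in E.*

*Proof.* Write A = {z = 0} and A′ = {t = 0} for the separatrices. There are points $(t_0,z_n)\in C$ with $0\ne z_n\to0$, where $t_0>0$ is small. It suffices to find points of C∖A′ converging to the circle {t = 0, |z| = r}, since C is then not analytic there.

Suppose that the generator is $t\partial_t+\lambda z(1+o(1))\partial_z$. If λ > 0, then λ is irrational and the singularity is linearizable. The holonomy of A is then an irrational rotation, which contradicts the discreteness of C on a punctured transversal. Otherwise choose θ with Re θ < 0 < Re λθ, and flow in the time direction θ until |z| = r. The final values of t are nonzero and tend to 0.

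If A is the weak separatrix of a saddle-node, take the generator $t^{k+1}\partial_t-z(1+o(1))\partial_z$. As t decreases along the positive axis, log|z| increases at a rate comparable to $t^{-k-1}$. So |z| reaches r at some $t_n>0$, and $t_n\to0$. ∎

Cut E at the corners that are saddle-nodes, and orient each such corner from the weak side to the strong side. This gives a finite oriented forest, so some part B has no outgoing edge. By Lemma 1, every singularity on B is either a nondegenerate corner of B, or a saddle-node at a smooth point of B with strong separatrix in B.

**Lemma 2.** *There is a divisor $Z=\sum m_iB_i$ with support B, with $m_i>0$ and $\gcd(m_i)=1$, such that $Z\cdot B_i=0$ for all i. The index of $B_i$ at a corner $B_i\cap B_j$ is $-m_j/m_i$.*

*Proof.* The two Camacho–Sad indices at a corner are reciprocal, and B is a tree. So there are $m_i\in\mathbb C^*$ giving the stated indices. The index theorem [CS] then says that $Z\cdot B_i=0$.

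The kernel of the intersection matrix of B is defined over ℚ and is totally isotropic. By the Hodge index theorem it has dimension one. So the $m_i$ can be taken to be coprime integers. They have the same sign, because a reduced singularity cannot have a positive rational eigenvalue ratio. ∎

**The cyclic cover.** Let ϑ denote a local generator of ℱ. By (Q2) and (Q3), Z has local equations $x_\alpha$ such that $\vartheta(x_\alpha)/x_\alpha$ vanishes on B. Their ratios are locally constant on B. As B is simply connected, we may assume that $x_\alpha/x_\beta=1$ on B.

Let N be a common multiple of the $m_i$. The equations $t_\alpha^N=x_\alpha$, glued so that $t_\alpha/t_\beta=1$ over B, define a cyclic cover of a neighbourhood U of B. It is connected because $\gcd(m_i)=1$. Its normalization has only singularities $uv=t^e$, lying over the corners. Resolve them minimally, to obtain
$$\pi:\tilde U\to U,\qquad Y=\pi^{-1}(B).$$
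The curve Y is connected, has simple normal crossings, and has the $t_\alpha$ as reduced equations.

The map π is locally monomial, so ϑ lifts to a logarithmic vector field. Away from the saddle-nodes, the lift does not vanish as a logarithmic field. Moreover $\vartheta(t_\alpha)/t_\alpha=0$ on Y. Hence:

* the nodes of Y are saddles with ratio −1;
* all other singularities on Y are saddle-nodes with strong separatrix in Y.

Call a local equation t of Y *normalized* if $t/t_\alpha=1$ on Y. Any local equation with ϑ(t)/t = 0 on Y is a constant multiple of a normalized one. This applies to a local first integral defining Y, to uv in (Q2), and to t in (Q3).

## 4. Fibration or concavity

**Proposition 3.** *One of the following holds.*

* **Fibred case.** *Z is the fibre over ∞ of a morphism P: X → ℙ¹ with connected fibres, and 1/P has an N-th root near Y.*
* **Concave case.** *Near Y there is a strictly plurisubharmonic function on Ũ∖Y tending to +∞ along Y.*

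*Proof.* Suppose that $t_\alpha/t_\beta\equiv1 \bmod t_\alpha^n$, as holds for n = 1. If the class in Theorem C is nonzero, we are in the concave case. Otherwise write the cocycle as $(f_\alpha-f_\beta)|_Y$. Replacing $t_\alpha$ by $t_\alpha(1-t_\alpha^nf_\alpha)^{-1/n}$ increases n by one.

If we reach n = N, we use Neeman's Mittag-Leffler argument (see [LPT, §2]). The $t_\alpha^{-N}$ define a section of $\mathcal O(\pi^*Z)/\mathcal O$. The resolved singularities are rational, so $R^1\pi_*\mathcal O=0$. Thus the section lifts to $\mathcal O(\pi^*Z)$ locally over U. Averaging over the deck group gives a section of $\mathcal O_X(Z)/\mathcal O_X$.

Since $H^1(X,\mathcal O_X)=0$, this section comes from some $P\in H^0(X,\mathcal O_X(Z))$. We have $Px_\alpha=1$ on B. So P is a morphism with polar divisor Z, and 1/P has the required root. The fibres are connected because Z is connected and primitive. ∎

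### Proof of Theorem C

**Step 1: a fibred model.** Remove one smooth point from each component of Y. What remains is Stein, so it has a Stein neighbourhood (Siu). Solving a Cousin problem there gives a function $w=t^{-n}$ such that t is an equation of Y and each $w-t_\alpha^{-n}$ is holomorphic.

Around each removed point take coordinates $(z,t_\alpha)$ with |z| < 4, and put $w'=t_\alpha^{-n}$. For 1 < |z| < 4 we have $w'=w+g(z,t)$, with g holomorphic. Reglue these bidiscs using (z,t) instead. This gives a surface 𝒴 on which t is a proper holomorphic function. Its central fibre is Y, and its other fibres $Y_t$ are smooth and connected.

Choose a cut-off χ(z) equal to 0 for |z| ≤ 2 and to 1 for |z| ≥ 3, and put γ = χg. Identify 𝒴 smoothly with the original neighbourhood by $w'=w+\gamma$ in the bidiscs and by the identity elsewhere. In charts outside the bidiscs put w′ = w and γ = 0. Then (w′,z) are holomorphic coordinates for the original complex structure, where z is a fibre coordinate.

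Put ℓ = log(1/|t|). On the neck uv = t near a node use z = log u. Give the fibres a smooth family of conformal metrics equal to |dz| on the necks. They have uniformly bounded geometry, and area and diameter O(ℓ). Norms ‖·‖ are fibrewise L² norms.

Choose a smooth lift $V=t\partial_t+b\,\partial_z$ of $t\partial_t$ as follows. Away from the necks, b = O(t) together with its derivatives. On a neck, b is a fixed function of log|u|/log|t| that passes from 0 to 1 on [1/3, 2/3]. Thus $b_{\bar z}=O(1/\ell)$ on the middle thirds of the necks, and $b_{\bar z}=O(t)$ elsewhere.

Call a function *tame* if it and each of its derivatives in $z,\bar z,\log t,\overline{\log t}$ are $O(\ell^A)$, with A depending on the derivative. Call a quantity *negligible* if it is $O(|t|\ell^A)$ for some A.

The mean-zero solution of a fibrewise Poisson equation with tame data is tame. Indeed, the first eigenvalue is at least $c\ell^{-2}$, so elliptic estimates bound the derivatives along fibres. For the other derivatives, apply V and $\bar V$ repeatedly to the equation. Their commutators with the Laplacian are fibrewise operators with tame coefficients.

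**Step 2: a harmonic representative.** Let $\theta=\gamma_{\bar z}\,d\bar z$. This is a fibrewise form supported in the annuli 2 ≤ |z| ≤ 3. At t = 0 it represents the given class, up to sign. Let f be the mean-zero solution of $\partial\bar\partial f=\partial\theta$ on the fibres. In each chart, h = f − γ is fibrewise harmonic. The form $\alpha=\bar\partial f-\theta=h_{\bar z}\,d\bar z$ is globally defined and antiholomorphic.

By Serre duality, some section of the dualizing sheaf of Y pairs nontrivially with the given class. Since the arithmetic genus is constant, it extends to a holomorphic family of forms $\psi_t$ on $Y_t$. These are bounded in our metrics, so $\|\psi_t\|^2=O(\ell)$. The integral $\int\alpha\wedge\psi_t=-\int\theta\wedge\psi_t$ has a nonzero limit. Therefore
$$\|\alpha\|^2\ge c/\ell. \tag{1}$$

We have $\|\partial f\|=\|\bar\partial f\|\le\|\theta\|=O(1)$. The function f is also uniformly bounded. To see this, write it as a sum with one term for each annulus. Each term has bounded energy, so it has bounded oscillation on its disc |z| ≤ 3 by elliptic estimates. Outside that disc it is harmonic, and the maximum principle applies.

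The gradient estimate for bounded harmonic functions, applied on the universal cover of a neck, now gives df = O(1/ℓ) on the middle thirds. Hence $\|b_{\bar z}f_z\|=O(\ell^{-3/2})$.

Since h is harmonic, $\beta=t\partial_t(h_{\bar z})\,d\bar z$ is a globally defined antiholomorphic form. Up to negligible terms,
$$\bar\partial(Vf)-\beta=b_{\bar z}f_z\,d\bar z.$$
The two terms on the left are orthogonal, so each has norm $O(\ell^{-3/2})$. The same holds for $\partial(\bar Vf)$ and $\bar t\partial_{\bar t}(h_z)\,dz$. Using $\|\partial F\|=\|\bar\partial F\|$ for $F=Vf$ and $F=\bar Vf$, we obtain
$$\|e\|=O(\ell^{-3/2}),\qquad \|e'\|_{L^2(2<|z|<4)}=O(\ell^{-3/2}), \tag{2}$$
where
$$e=|w|\big(|h_{w\bar z}|+|h_{\bar wz}|\big),\qquad e'=e+|w|\big(|h_{wz}|+|h_{\bar w\bar z}|\big).$$

**Step 3: the Levi form.** Put W = w + f = w′ + h, a global function. We compute the complex Hessian of |W|² in the coordinates (w′,z). Each w-derivative of a tame function gains a factor 1/|w|. So, up to negligible terms, the entries are
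$$L_{11}=1,\qquad L_{12}=\overline{h_z}+O(e),\qquad L_{22}=|h_z|^2+|h_{\bar z}|^2+2\operatorname{Re}(\bar w\,D\bar Dh).$$
Here D is the z-derivative at fixed w′. Outside the annuli 2 < |z| < 4 we have $D\bar Dh=h_{z\bar z}=0$. On them the chain rule gives, up to negligible terms,
$$\bar w\,D\bar Dh=-\bar w\big(\gamma_{z\bar z}h_w+\overline{\gamma_{z\bar z}}\,h_{\bar w}\big)+O(e').$$
Since $\gamma_{\bar z}$ has compact support, integration by parts and (2) show that this expression has integral $O(\ell^{-3/2})$.

Up to negligible terms, the determinant of the Hessian is
$$J=|h_{\bar z}|^2+2\operatorname{Re}(\bar w\,D\bar Dh)+O(e^2+e|h_z|).$$
It transforms as a density on the fibres, up to negligible terms, because ∂w′/∂w − 1 is negligible. Patch it to a tame density, still called J. By (1), (2) and $\|h_z\|=O(1)$,
$$\int_{Y_t}J\ \ge\ c/\ell-O(\ell^{-3/2})\ \ge\ c'/\ell.$$

Solve a Poisson equation to find a real tame φ such that $J+\varphi_{z\bar z}$ is a constant multiple of the area density on each fibre. The multiple is at least $c''\ell^{-2}$. The Hessian of |W|² + φ then has first entry 1 + o(1). Its determinant is $J+\varphi_{z\bar z}$ up to a negligible term, hence positive. So |W|² + φ is strictly plurisubharmonic near Y, and it tends to +∞. ∎

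## 5. The transverse structure near Y

Glue normalized equations by a partition of unity, using the coordinates of (Q2) and (Q3) near the singular points. This gives a smooth function t on Ũ, which is a locally trivial fibration with compact connected fibres over a punctured disc. Sectors in Ũ are defined by arg t. Let Ũ° be Ũ with a small region {|z| < r} removed at each saddle-node.

### 5.1. Properness forces abelian holonomy

Remove from Y the saddle-nodes and the non-linearizable nodes, and call the connected components of what remains *pieces*. Along a piece, Y has normalized equations s that are first integrals. Their continuation defines the holonomy group of the piece, which is tangent to the identity.

By the proof of Lemma 1, π⁻¹(C) accumulates on every component of Y. On a general transversal it therefore gives a holonomy-invariant set that accumulates at 0 and nowhere else.

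**Lemma 4.** *The holonomy group of each piece is abelian and nontrivial. The nontrivial elements of all these groups have the same order k.*

*Proof.* We use an elementary case of the Shcherbakov–Nakai argument. Suppose that the group of a piece contains h and g ≠ id, with g of larger order than h. After inverting h if necessary, some point of our invariant set lies in a small attracting petal of h.

In a Fatou coordinate, h(τ) = τ + 1 and g(τ) = τ + ε(τ), where ε is nonzero and tends to 0 at infinity. If our point is τ₀, then
$$h^{-n}gh^n(\tau_0)=\tau_0+\varepsilon(\tau_0+n).$$
These points accumulate at τ₀, a contradiction. So all nontrivial elements have the same order. A nontrivial commutator would have larger order, so the group is abelian.

By (Q2), adjacent pieces have the same order. A piece adjacent to a removed point has nontrivial holonomy. If Y is a single piece with trivial holonomy, then there is a holomorphic first integral with compact fibres near Y. This would make C algebraic. ∎

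Fix a general transversal T and a nontrivial holonomy map h on it. Multiply all normalized equations by one constant so that (Q1) applies to h. Write $w=t^{-k}$; on transversals we use the asymptotically equal function $s^{-k}$.

**Uniqueness principle.** *Let g have order k. On a sector of opening greater than π/k there is at most one g-invariant form (1 + o(1)) dw.*

Indeed, such a sector contains an open set of points whose forward or backward orbits tend to 0 inside a closed subsector. The ratio of two such forms is constant on these orbits and tends to 1.

**Lemma 5.** *On the part of Ũ° over $\Sigma_j$ there is a closed holomorphic form $\Omega_j$ defining ℱ, equal to $d\tau_j$ on T. It is (1 + o(1)) dw on all transversals, and its local primitives are w + o(w), uniformly up to the nodes.*

*Proof.* Suppose that a form (1 + o(1)) dw on a transversal is invariant under one nontrivial holonomy map of a piece. By commutativity and uniqueness, it is invariant under the whole group. So it extends along the piece.

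At a non-linearizable node, (Q2) shows that $dw/d\log u=kA$ is bounded along leaves. Join a point (u,v) to {|u| = r} inside its leaf by increasing |u| radially. This changes w by O(log|w|). Transport along these paths extends the form across the node, with primitives w + o(w). By Cauchy's estimates, the extension is (1 + o(1)) dw on a transversal to the other branch. It is invariant under the local holonomy of that branch.

Starting from $d\tau_j$, we reach every piece in this way. By uniqueness, the result does not depend on the route. ∎

The sectors and their overlaps in Ũ° all retract onto a fibre of t. Take a loop in an overlap, and let λ and λ′ be the periods of $\Omega_j$ and $\Omega_{j+1}$ on it. Push the loop towards Y and continue the identity in (Q1) along it. This gives
$$\lambda'=\lambda+f_j(\tau+\lambda)-f_j(\tau).$$
Letting |Im τ| → ∞ shows that λ′ = λ and that λ is a period of $f_j$. So all the $\Omega_j$ have the same group of periods Λ, this group contains a, and every $f_j$ is Λ-periodic. There are two cases.

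**Case I: every $f_j$ is constant.** The $\Omega_j$ glue to a form Ω. At a saddle-node, uniqueness gives $\Omega=b^{-1}d\log K_i$ on each sector of (Q3). So Ω extends meromorphically to Ũ∖Y. It has a pole of order k + 1 at general points of Y. By Levi's theorem, it is meromorphic on Ũ.

**Case II: some $f_j$ is nonconstant.** Then Λ is discrete. It is real, because $f_j$ has a limit at infinity. Rescale so that Λ = ℤ. The first integrals $H_j=\exp(2\pi i\int\Omega_j)$ are single-valued, and
$$\log|H_j|=-2\pi\operatorname{Im}w+o(|w|),\qquad H_{j+1}=\phi_j(H_j). \tag{3}$$
Here $\phi_j$ is a germ of biholomorphism fixing 0 or ∞. From now on we use sectors of half-width 3π/(4k).

### 5.2. The transition maps are Möbius

**Proposition 6.** *In Case II, every $\phi_j$ is a Möbius transformation. Each $H_j$ extends meromorphically to its whole sector in Ũ∖Y.*

*Proof when Y contains a saddle-node.* At a saddle-node, let m ∈ ℤ be the period of $\Omega_j$ on the circle |z| = r. The local holonomy translates $\tau_j$ by −m. By (Q3), it translates w by −2πi/b + o(1). Hence m = 2πi/b ≠ 0, and the sectors of (Q3) are our sectors. Uniqueness gives $H_j=c_jK_j^m$, which is the required extension.

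Suppose that m > 0, and consider an overlap where $H_j\to\infty$. There $K_{j+1}=\alpha K_j+\beta$, so
$$\phi_j(c_jK^m)=c_{j+1}(\alpha K+\beta)^m.$$
The left side is unchanged when K is multiplied by an m-th root of unity. So m = 1 or β = 0, and in both cases $\phi_j$ is affine. In the same way, a saddle-node with m < 0 makes every $\phi_j$ at 0 a Möbius map.

By Stokes' theorem on a fibre of t in Ũ°, the integers m sum to zero. So both signs occur.

*Proof when Y contains no saddle-node.* Now Ũ° = Ũ. The fibred case is impossible: $H_j$ would be holomorphic, hence constant, on the compact fibres in its sector, and P would be a first integral.

So we are in the concave case. Summing the function of Proposition 3 over the deck group shows that X∖B is strongly pseudoconvex. By Grauert's theorem and the embedding theorem for Stein spaces, there is a proper holomorphic map $X\setminus B\to\mathbb C^q$ that is an embedding outside a compact set.

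Fix j, and write $H=H_j$, $H'=H_{j+1}$ and $\phi=\phi_j$. After taking reciprocals if necessary, φ is a germ at 0.

Let c ∈ ℂ*. By (3), the smooth curve {H = c} approaches Y inside arbitrarily narrow sectors about the central ray of $\Sigma_j$. This holds locally uniformly in c. The curve meets T in points tending to 0. The map π is injective on a narrow sector. So we obtain nonempty, pairwise disjoint germs of closed curves $\Gamma_c$ at infinity in $\mathbb C^q$. Define $\Gamma'_c$ from H′ in the same way.

Let I(c) be the family of moments
$$I(c)(\psi)=\int_{\Gamma_c\cap\{\|x\|=r\}}\psi,$$
and define I′(c) likewise. Each moment is independent of large r. It is holomorphic in c ∈ ℂ*, being the integral of a holomorphic form over a continuous family of cycles in the level curves of H.

For small c, the curves {H = c} and {H′ = φ(c)} agree on the overlap. By (3), their union stays near Y and away from the outer sides of the two sectors. It is therefore a closed curve in Ũ∖Y, and Stokes' theorem gives
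$$I(c)+I'(\phi(c))=0\qquad\text{for small }c. \tag{4}$$

*Claim 1: neither I nor I′ vanishes identically.* Suppose that I(c) = 0 with c small. By (Q4), $\Gamma_c$ is the whole germ at infinity of a closed curve A.

Take a point of T in the overlap at which H = c. Its h-orbit tends to 0 along the central ray of $\Sigma_j$ in one direction, and along that of $\Sigma_{j+1}$ in the other. The orbit lies in a single leaf, whose image lies in A by analytic continuation. So $\Gamma_c$ meets $\Gamma'_{\phi(c)}$ arbitrarily far out.

This requires a deck transformation σ that rotates the first ray to the second, and there is at most one such σ. Uniqueness gives $\sigma^*\Omega_{j+1}=-\Omega_j$, so H′∘σ = κ/H for a constant κ ≠ 0. Then cφ(c) = κ, which is false for small c. The argument for I′ is the same.

*Claim 2: if I(c₁) = I(c₂) with c₁ ≠ c₂, then I(c₁) = 0, and likewise for I′.* By (Q4), $\Gamma_{c_1}-\Gamma_{c_2}$ is the germ at infinity of a holomorphic chain. The positive part of this chain has germ $\Gamma_{c_1}$. Hence I(c₁) = 0.

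Now consider the analytic set
$$\{(c,c')\in(\mathbb C^*)^2:\ I(c)+I'(c')=0\}.$$
By the two claims, it is not all of (ℂ*)². By (4), it has a one-dimensional irreducible component R containing the graph of φ near 0. Both projections of the normalization of R are nonconstant, and by the claims they are injective off a countable set. Being open maps, they are injective.

So φ extends univalently to a domain G ⊂ ℂ*, and its graph is closed in (ℂ*)². As c tends to a point of ∂G ∩ ℂ*, the value φ(c) leaves every compact subset of ℂ*. It cannot accumulate at 0, by injectivity, so it tends to ∞. By Radó's theorem, 1/φ extended by zero is holomorphic on ℂ*. Thus φ is meromorphic on ℂ and injective away from its poles. It is therefore a Möbius transformation. ∎

## 6. Globalization

Choose algebraically independent ξ, η ∈ ℂ(X), with ξ = P in the fibred case. Then ℱ is generated by $\delta=\partial_\xi+p\,\partial_\eta$ for some p ∈ ℂ(X). We use the standard equation for a transverse projective structure (cf. [Ca]):
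$$\delta S+2p_\eta S+p_{\eta\eta\eta}=0. \tag{5}$$

Say that M ≠ 0 has *weight d*, for an integer d ≥ 1, if $\delta M+d\,p_\eta M=0$. For such an M put
$$\mathcal S(M)=A_\eta-\tfrac12A^2,\qquad A=\frac1d\,\frac{M_\eta}{M}.$$
Since $[\partial_\eta,\delta]=p_\eta\partial_\eta$, we have $\delta A+p_\eta A+p_{\eta\eta}=0$. Differentiating once more shows that 𝒮(M) solves (5). If H is a nonconstant first integral, then $H_\eta$ has weight 1, and $\mathcal S(H_\eta)$ is the Schwarzian derivative {H, η}.

Define $S_0=\{\int\Omega,\eta\}$ in Case I and $S_0=\{H_j,\eta\}$ in Case II. By §5, $S_0$ is a well-defined meromorphic function on Ũ∖Y. Near a general point of Y, with local first integral s, we have
$$\{H,\eta\}=\{H,s\}\,s_\eta^2+\{s,\eta\}.$$
In Case II,
$$\{H_j,s\}=\{\tau_j,s\}+2\pi^2(d\tau_j/ds)^2\quad\text{has a pole of order exactly }2k+2. \tag{6}$$
So in both cases $S_0$ is meromorphic on Ũ, by Levi's theorem.

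**Proposition 7.** *Equation (5) has a solution in ℂ(X).*

*Proof.* In the concave case, Y has a strongly pseudoconcave neighbourhood. By Andreotti's theorem [A], any three meromorphic functions on it are algebraically dependent. So $S_0$ is algebraic over ℂ(X). Since (5) is affine in S, the average of the conjugates of $S_0$ is a rational solution.

In the fibred case, first average $S_0$ over the deck group. Put 𝕜 = ℂ(P) and L = ℂ(X). Let K be the field of meromorphic germs at ∞ ∈ ℙ¹. By relative GAGA, the averaged solution lies in the fraction field of $L\otimes_{\Bbbk}K$.

Embed (K, d/dP) in a sufficiently saturated and homogeneous differentially closed field 𝕌. The group 𝒢 of differential automorphisms of 𝕌 over 𝕜 has fixed field 𝕜. Since P has connected fibres, $L\otimes_{\Bbbk}\mathbb U$ is a domain; let L′ be its fraction field. The derivations δ and $\partial_\eta$ extend to L′, with $\partial_\eta=0$ on 𝕌. The group 𝒢 acts on L′, commutes with both derivations, and has fixed field L. It suffices to find a 𝒢-invariant solution in L′.

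If the solution in L′ is unique, it is invariant. Otherwise the difference of two solutions is an element M of weight 2. If all elements of weight 2 are proportional over 𝕌, then 𝒮(M) is invariant.

In the remaining case, the field $F=\ker\delta\subset L'$ is not contained in 𝕌. It is linearly disjoint from 𝕌 over the algebraically closed field of constants F ∩ 𝕌. So F is the function field of a curve over those constants, of some genus g, and 𝒢 preserves F.

* If g = 0, let H be a generator of F. It is unique up to a Möbius transformation, so {H, η} is invariant.
* If g ≥ 1, the Wronskian of a basis of regular differentials has the form $f\,(dH)^d$, with f, H ∈ F and d = g(g+1)/2. It is canonical up to a constant. So $fH_\eta^d$ has weight d, and $\mathcal S(fH_\eta^d)$ is invariant. ∎

### Proof of Theorem A

Let S be a rational solution of (5), and put $\omega_0=d\eta-p\,d\xi$. Equation (5) is the integrability condition for the Riccati form
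$$dz+\omega_0-z\,p_\eta\,d\xi+\tfrac12z^2\,(S\omega_0-p_{\eta\eta}\,d\xi).$$
Its restriction to z = 0 defines ℱ. So ℱ is transversely projective, and its developing maps are the first integrals H with {H, η} = S. Apply (Q5) to this connection.

*Alternative 1.* Restricting the closed form to our section gives an algebraic integrating factor M of ω. The ratio of two conjugates of M is an algebraic first integral, hence a constant. Taking the norm shows that a power of M is rational. This is (b).

*Alternative 2.* The foliation ℱ is the pull-back of a Riccati foliation over a curve. The map to the ruled surface is dominant, since ℱ has no rational first integral. The curve is rational, since X is. This is (a).

*Alternative 3.* The connection is regular, with Zariski dense monodromy. The difference S − S₀ induces an h-invariant meromorphic quadratic differential q on T.

Suppose that $q=cs^m(1+\cdots)\,ds^2\ne0$. Comparing the coefficients of $s^k$ in $h^*q/q=1$ gives m = −2k − 2. A constant multiple of √q is then an invariant form (1 + o(1)) dw, so it equals every $d\tau_j$. It follows that q = 0 in Case II, and that q is a constant multiple of Ω² in Case I.

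By regularity, a developing map on T is, up to a Möbius transformation, of the form $s^\alpha g(s)$ or $\log s+g(s)$ with g meromorphic. Its Schwarzian has at most a double pole. In Case II this contradicts q = 0 and (6). So we are in Case I.

In the concave case, Andreotti's theorem shows that Ω/ω is algebraic over ℂ(X). We obtain (b) as in Alternative 1.

In the fibred case, the developing map near Y is a Möbius transform of $\int\Omega$ or of $\exp(\lambda\int\Omega)$, for a constant λ. General fibres of P near Z lift to Ũ, so the projective monodromy on them is abelian. Over a suitable Zariski open subset of ℙ¹, and away from the poles of the connection, P is a locally trivial fibration with connected fibres. The fibre monodromy is therefore an abelian normal subgroup of a Zariski dense subgroup of PSL₂(ℂ), so it is trivial.

Hence the projective monodromy factors through the base. A regular connection is determined birationally by its monodromy [D]. So the projective connection is a pull-back from ℙ¹, and (a) holds as in Alternative 2. ∎

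### Proof of Corollary B

Let G be a nonconstant meromorphic first integral, and suppose that there is no rational one. By the Darboux–Jouanolou theorem, there are only finitely many invariant algebraic curves. So some level set of G has a transcendental component, and Theorem A applies.

Now let G be entire. In case (b), $\int f^{1/d}\omega$ is a Liouvillian first integral.

In case (a), the map (P,Q) restricts to a finite unramified cover of a Zariski open set O ⊂ ℙ¹×ℙ¹. The elementary symmetric functions of G on its fibres are holomorphic first integrals of the Riccati equation on O. One of them, say g, is nonconstant.

Suppose that the Riccati equation has no algebraic solution, where Q = ∞ counts as a possible solution. Then no leaf through a general vertical line stays in the complement of O. By holonomy, g extends holomorphically to that whole line, so it is constant on it. Since the line is transverse to the foliation, g is constant, a contradiction.

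So there is an algebraic solution. The Riccati equation then reduces to a linear first-order equation over an algebraic extension, and two quadratures give a Liouvillian first integral. ∎

## 7. Sharpness

**Example 1: (a) without (b).** The field $\partial_x+(x-y^2)\partial_y$ has the meromorphic first integral
$$\frac{\mathrm{Ai}'(x)-y\,\mathrm{Ai}(x)}{\mathrm{Bi}'(x)-y\,\mathrm{Bi}(x)}.$$
It is classical that it has no Liouvillian first integral. So "entire" cannot be replaced by "meromorphic" in the last sentence of Corollary B.

**Example 2: (b) without (a).** Let s² = f(x) be an elliptic curve, with f cubic. Choose σ = (αx + β) dx/s with period group 2πiℤ. Put
$$g=\frac{y-s}{y+s},\qquad \Omega_0=d(ys)+\sigma,\qquad \Omega=\Omega_0+\frac{dg}{g}.$$
The form sΩ is rational in (x,y), so it defines a polynomial foliation. Let $G=g\exp(ys+\int\sigma)$, integrating from a root of f. The involution s ↦ −s sends G to 1/G. So G + 1/G is a meromorphic first integral on ℂ².

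Consider the smooth completion of an algebraic curve through a general point of the double cover. On it, Ω₀ has no residues.

* If x is constant on the curve, then Ω₀ = s dy has a multiple pole, and dg/g has nonzero residues.
* Otherwise, the trace of Ω₀ to the elliptic curve is cohomologous to a positive multiple of σ. Its periods are imaginary and not all zero. So Ω₀ is neither holomorphic nor exact.

In both cases Ω has a multiple pole. It is also not exact, since exactness would force g to be constant and Ω₀ to be exact.

In particular there is no rational first integral, so there are transcendental invariant curves. Suppose that (a) held, and take (ξ,η) = (P,Q). Then S = 0 solves (5), and it differs from {∫Ω, η} by a constant multiple of $(\Omega/\omega_0)^2$. Hence ∫Ω, or exp(λ∫Ω) for some λ ≠ 0, would be a Möbius function of Q on general fibres of P. On those fibres Ω would be exact or would have only simple poles, a contradiction.

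**Example 3: one proper leaf does not give a meromorphic first integral.** Let λ be real and irrational, and consider $x\partial_x+((\lambda+x)y+1)\partial_y$. It leaves invariant the graph of the transcendental entire function $y_0=\sum a_nx^n$, where $a_0=-1/\lambda$ and $a_n=a_{n-1}/(n-\lambda)$. The other solutions $y_0+cx^\lambda e^x$ are not proper.

The graph of y₀ over ℂ* is a proper trajectory of type ℂ*. So the assertion in [Bu] that all trajectories are then proper needs an additional hypothesis.
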